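\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rhoELS}{\rho^{\mathrm{ELS}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Ht}{ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
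\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{How often does a Calabi--Yau triple cover have a rational point?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A general form $F$ of bidegree $(3,3)$ on $\P^1\times\P^1$ defines a K3 surface $w^3=F$. We prove that $100\%$ of these surfaces over $\Q$, ordered by the height of $F$, satisfy the Hasse principle. The proportion with a rational point is a product of local densities, and it exceeds $99.99\%$. On almost every locally soluble surface the rational points are Zariski dense, and even dense in the real locus. The same holds for the Calabi--Yau triple covers of $(\P^1)^n$ in every dimension $n\ge2$, and the Hasse principle statement holds for all cyclic triple covers of a product of at least two projective spaces whose branch locus has degree $3$ on a factor $\P^1$. The points are produced by the recently announced $3$-converse theorem for elliptic curves, applied to curves of $j$-invariant $0$.
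\end{abstract}

\maketitle

\section{Introduction}

Poonen and Voloch \cite{PV} conjectured that almost all hypersurfaces of degree $d$ in $\P^n$ over $\Q$ satisfy the Hasse principle when $d\le n$, and that almost none have a rational point when $d\ge n+2$. The first half is now a theorem, due to Browning, Le Boudec, and Sawin \cite{BLS} and, for cubic surfaces, to Browning and Zanoli \cite{BZ}. Beneish and Keyes \cite{BK} computed the resulting densities for cubic hypersurfaces.

Between the two ranges lie the varieties with trivial canonical bundle. In dimension one the Hasse principle fails for a positive proportion of them, as Bhargava showed for plane cubics \cite{Bh}. We show that in every dimension at least two there is a natural family of Calabi--Yau varieties, again given by a cubic equation, for which it holds $100\%$ of the time.

Fix positive integers $r$, $n_1,\dots,n_r$, and $e_1,\dots,e_r$. Put $B=\P^{n_1}\times\dots\times\P^{n_r}$, with blocks of coordinates $s=(s_1,\dots,s_r)$. Let $F(x,y;s)$ be a form of degree $3$ in $(x,y)$ and of degree $3e_i$ in $s_i$. It defines a cyclic triple cover of $\P^1\times B$,
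\begin{equation}\label{eq:X}
X_F\colon\quad w^3=F(x,y;s).
\end{equation}
Thus $X_F$ has a point over a field exactly when $F$ takes a value that is a cube, possibly zero, at some argument with no block equal to zero.

When $X_F$ is smooth, its canonical bundle is the pullback of $\mathcal O(0,2e_1-n_1-1,\dots,2e_r-n_r-1)$. So $X_F$ is Calabi--Yau when $n_i=2e_i-1$ for all $i$. The first case is $B=\P^1$ and $e_1=1$. Here $X_F$ is a K3 surface, the intersection of a cubic threefold with a quadric cone in $\P^4$. These surfaces form Kond\=o's nine-dimensional family \cite{Kondo}, whose very general member has Picard rank $2$.

Let $N$ be the number of coefficients of $F$, and let $\Ht(F)$ be their Euclidean norm. With $F$ running over $\Z^N$, put
\begin{align*}
\rho&=\lim_{A\to\infty}\frac{\#\{F:\Ht(F)\le A,\ X_F(\Q)\ne\emptyset\}}{\#\{F:\Ht(F)\le A\}},\\
\rhoELS&=\lim_{A\to\infty}\frac{\#\{F:\Ht(F)\le A,\ X_F(\Q_v)\ne\emptyset\text{ for all }v\}}{\#\{F:\Ht(F)\le A\}}.
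\end{align*}
Let $\rho(p)$ be the Haar measure of the set of $F\in\Z_p^N$ with $X_F(\Q_p)\neq\emptyset$.

\begin{theorem}\label{thm:main}
For every choice of $r$, $n_i$, and $e_i$, both limits exist and
\[\rho=\rhoELS=\prod_p\rho(p)>0.9999.\]
In particular, $100\%$ of the varieties $X_F$ satisfy the Hasse principle. Moreover, $100\%$ of the everywhere locally soluble ones have infinitely many rational points.
\end{theorem}

When every factor is a line we can say more.

\begin{theorem}\label{thm:dense}
Let $n\ge2$, and let $F$ run over the forms of multidegree $(3,\dots,3)$ on $(\P^1)^n$. For $100\%$ of the everywhere locally soluble $X_F$, the set $X_F(\Q)$ is Zariski dense in $X_F$ and dense in $X_F(\R)$.
\end{theorem}

Both theorems rely on the following result, which is used once, for curves $Y^2=W^3+c$.

\begin{theorem}[{\cite{OA}; see \cite[Corollary 1.3(ii)]{CTS}}]\label{thm:converse}
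Let $E/\Q$ be an elliptic curve with $E(\Q)[3]=0$ and $\dim_{\F_3}\Sel_3(E)=1$. Then $\Sha(E)[3]=0$ and $E(\Q)$ has rank $1$.
\end{theorem}

This is a consequence of the $p$-converse to the theorem of Gross--Zagier and Kolyvagin announced by OpenAI; see also the notes \cite{Notes}. Converse theorems for CM curves at nonsplit primes were announced earlier by Kriz \cite{Kriz} and by Fan and Wan \cite{FW}. We cite all of these as preprints. A reader who prefers may take Theorem \ref{thm:converse} for $j=0$ as a hypothesis. It follows from the finiteness of $\Sha(E)[3^\infty]$, and all our other inputs are classical.

\begin{remark}[the size of the points]
The method of \cite{BLS,BZ} counts points of height polynomial in $A$. Heuristically, a K3 surface \eqref{eq:X} of height $A$ has about $A^{-2/3}(\log H)^2$ points of height at most $H$. Its first point should therefore be exponentially large, and out of reach of that method. We do not count points at all. We find a rational fibre of $X_F\to B$ that is an elliptic curve of rank one.
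\end{remark}

The closest earlier work on K3 surfaces is that of Colliot-Th\'el\`ene and Skorobogatov \cite{CTS}. They use the converse theorem to prove the Hasse principle, in some cases with the Brauer--Manin obstruction, for certain Kummer surfaces of product type and certain genus one pencils with full rational $2$-torsion and rational singular fibres. The general surface \eqref{eq:X} has none of this structure. Its fibres are the curves $w^3=f(x,y)$, which Bhargava, Elkies, and Shnidman \cite{BES} used to compute the average size of a $3$-isogeny Selmer group. Local solubility of superelliptic curves was studied in \cite{BK2}.

Several ideas below are borrowed. Shrinking a Selmer group by twisting, while keeping one chosen class, is the method of Swinnerton-Dyer \cite{SD}, and we carry it out in the manner of Mazur and Rubin \cite{MR}. Second moments over the fibres of a random fibration were used for conic bundles by Skorobogatov and Sofos \cite{SS} and by Frei and Sofos \cite{FS}. The passage from one fibre of positive rank to Theorem \ref{thm:dense} uses the ramified multisections of Bogomolov and Tschinkel \cite{BT}.

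\begin{remark}[what is not proved]
The argument gives no rate of convergence. It uses the $3$-isogeny on the fibres in an essential way, so it does not treat general pencils of plane cubics. It also says nothing about hypersurfaces of degree $n+1$ in $\P^n$, or about the exact proportion of soluble plane cubics.
\end{remark}

In Section \ref{sec:ELS} we reduce Theorem \ref{thm:main} to a statement about fibres and outline its proof. In Section \ref{sec:fact} we determine which binary cubic forms are likely to occur as fibres over $\Z_p$. In Section \ref{sec:descent} we construct many soluble curves with prescribed local behaviour, and in Section \ref{sec:one} we show that almost every locally soluble $X_F$ contains one. Section \ref{sec:dense} proves Theorem \ref{thm:dense}, and Section \ref{sec:num} proves the numerical bound.

\section{Everywhere local solubility}\label{sec:ELS}

Let $V$ be the space of binary cubic forms $f=ax^3+bx^2y+cxy^2+dy^3$, with discriminant
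\[\Delta(f)=b^2c^2-4ac^3-4b^3d-27a^2d^2+18abcd.\]
The group $G=\SL_2$ acts on $V$ by $(\gamma f)(x,y)=f((x,y)\gamma)$, preserving $\Delta$. It acts on the forms $F$ in the same way. If $\Delta(f)\ne0$, then $C_f\colon w^3=f(x,y)$ is a smooth plane cubic. Put
\[\cS=\{f\in V(\Q):\Delta(f)\ne0\text{ and }C_f(\Q)\text{ is infinite}\}.\]
This set is stable under $G(\Q)$ and under multiplication by nonzero rational cubes.

We represent each point of $B(\Q)$ by a tuple $s$ of primitive integer vectors and write $F_s=F(x,y;s)\in V$. The fibre of $X_F\to B$ over $s$ is $C_{F_s}$. Our main task is the following statement. The open sets in it are needed only for Theorem \ref{thm:dense}.

\begin{theorem}\label{thm:fibre}
For each $s\in B(\Q)$, let $U_s$ be a dense Zariski open subset of the space of forms $F$. Let $\cB$ be the set of $F\in\Q^N$ for which no $s\in B(\Q)$ satisfies both $F\in U_s$ and $F_s\in\cS$. Then $\cB\cap\Z^N$ has upper density at most $1-\prod_p\rho(p)$.
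\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}, given Theorem \ref{thm:fibre}]
The set of $F\in\Z_p^N$ with $X_F(\Q_p)\ne\emptyset$ is closed, by compactness. Hence the everywhere locally soluble $F$ have upper density at most $\prod_{p\le z}\rho(p)$ for every $z$. By Theorem \ref{thm:fibre}, the $F$ with $X_F(\Q)$ infinite have lower density at least $\prod_p\rho(p)$. The numerical bound is Proposition \ref{prop:num}.
\end{proof}

Any two fibres of a random $X_F$ are independent once we condition on all local data. So one would like to show that each locally soluble fibre is soluble with positive conditional probability. There are two obstacles.

The first is arithmetic. A form $f$ of fundamental discriminant gives an element of order $3$ in a quadratic class group if it is irreducible. For all that is known, almost all such forms could have their discriminants in a set of density zero, with very large Selmer groups; compare \cite{HB}. We avoid this by using primes $q$ modulo which some fibre has a \emph{triple} root. In a pencil this happens only with probability about $1/q$. But $\sum 1/q$ diverges, so almost every pencil has many such primes. Allowing ramification at them lets us construct the required classes by global duality.

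The second obstacle is that this construction controls only the local $G$-orbits of $f$, while the fibres of $X_F$ fill a thin part of each orbit. We overcome this by letting the fibre approach a singular one $\ell$-adically. This moves it to infinity in an orbit of $G(\Q_\ell)$, and mixing on $G(\Q)\backslash G(\A)$ then removes the dependence on the position within the orbit.

\section{Factorization probabilities}\label{sec:fact}

\subsection{Orbits of binary cubic forms}
Let $K$ be a field of characteristic zero, let $k\in K^\times$, and fix $\sqrt k\in\overline K$. Write $M_k$ for $\Z/3\Z$ with Galois acting through the character of $K(\sqrt k)/K$. If $f=\prod_{i=1}^3(a_ix-b_iy)$ has discriminant $k$, then
\[(a_1b_2-a_2b_1)(a_2b_3-a_3b_2)(a_3b_1-a_1b_3)=\sqrt k\]
for exactly one cyclic ordering of its roots. This ordering makes the set of roots a torsor under $M_k$. We denote its class by $\beta(f)\in H^1(K,M_k)$.

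The class $\beta(f)$ vanishes exactly when $f$ has a root in $\P^1(K)$. Replacing $f$ by $f(x,-y)$ changes its sign. We have $\beta(\lambda f)=\beta(f)$, provided that we take $\lambda^2\sqrt k$ as the square root of $\Delta(\lambda f)$.

The form $f^\circ_k=x^2y-\frac k4y^3$ has discriminant $k$, and $C_{f_k^\circ}$ is the elliptic curve $E_k\colon Y^2=W^3+k/4$. The origin and the points with $W=0$ form a subgroup isomorphic to $M_k$. It is the kernel of an isogeny $\phi\colon E_k\to E_{-27k}$, and the dual isogeny has kernel $M_{-27k}$. The next lemma is well known; see \cite{BES}.

\begin{lemma}\label{lem:orbits}
The map $\beta$ is a bijection from the set of $G(K)$-orbits of forms of discriminant $k$ to $H^1(K,M_k)$. The curve $C_f$ is the torsor under $E_k$ given by the image of $\beta(f)$.
\end{lemma}

\begin{proof}
The subgroup of $G(\overline K)$ preserving the roots of $f_k^\circ$ has order $12$, and it scales $f_k^\circ$ by all fourth roots of unity. Hence $G(\overline K)$ is transitive on the forms of discriminant $k$, and the stabilizer has order $3$ and rotates the roots. The first claim follows since $H^1(K,G)$ is trivial. The stabilizer acts on $C_{f_k^\circ}$ without fixed points and permutes the points with $w=0$, so it acts by translations by $M_k$. Twisting gives the second claim.
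\end{proof}

\subsection{Local fibres}
Let $\Sigma_p$ be the set of tuples $\sigma=(\sigma_1,\dots,\sigma_r)$ of primitive vectors $\sigma_i\in\Z_p^{n_i+1}$, with its uniform probability measure. Let $\Sigma_\infty$ be the set of tuples of nonzero real vectors, with Lebesgue measure. Put $e=e_1$. We write $\lambda\sigma$ for the result of scaling the first block only, so that $F_{\lambda\sigma}=\lambda^{3e}F_\sigma$. For a form $F$ over $\Q_v$, put
\[O_v(F)=\{\gamma F_\sigma:\gamma\in G(\Q_v),\ \sigma\in\Sigma_v,\ \Delta(F_\sigma)\ne0\}.\]

If $\Delta(f)\neq0$, then the map
\begin{equation}\label{eq:etale}
G\times\mathbb G_m\to V,\qquad(\gamma,\lambda)\mapsto\lambda^{3e}\gamma f
\end{equation}
is \'etale in every characteristic not dividing $6e$. Indeed, no nonzero vector field on $\P^1$ vanishes at three points, and scaling changes $\Delta$ to first order. In particular $O_v(F)$ is open, and $(\gamma,\sigma)\mapsto\gamma F_\sigma$ is a submersion wherever $\Delta(F_\sigma)\ne0$.

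It will suffice to look at one line in $B$. For a scalar $\tau$, let $F_\tau$ be the fibre at $\sigma_1=(1,\tau,0,\dots,0)$ and $\sigma_i=(1,0,\dots,0)$ for $i>1$. This is a $V$-valued polynomial in $\tau$ of degree at most $3e$, with derivative $F'_\tau$. If $F\in\Z_p^N$ is Haar random, then so are its coefficients.

\begin{definition}
Let $p\nmid6e$ and $F\in\Z_p^N$. We call the prime $p$
\begin{itemize}
\item \textbf{full} if $O_p(F)$ contains every $f\in V(\Z_p)$ of unit discriminant;
\item \textbf{nodal} if the polynomial $\Delta(F_\tau)$ has a simple root in $\F_p$;
\item \textbf{Eisenstein} if $p\equiv2\pmod 3$ and, for some $\tau\in\Z_p$, the reduction of $F_\tau$ is nonzero and has a triple root at which the reduction of $F'_\tau$ does not vanish.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:reach}
Let $q\nmid 6e$ be a prime and $F\in\Z_q^N$.
\begin{enumerate}
\item If $q$ is nodal, then $\tau\mapsto\Delta(F_\tau)$ maps some residue class modulo $q$ isometrically onto $q\Z_q$. For $\tau$ in this class, $F_\tau$ is primitive and has a root in $\P^1(\Q_q)$. In particular, $f_k^\circ\in O_q(F)$ for all nonzero $k\in q\Z_q$.
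\item If $q$ is Eisenstein, then $x^3+\kappa y^3\in O_q(F)$ for all $\kappa$ of valuation $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The gradient of $\Delta$ vanishes at every form $ax^3$. So at a simple root of $\Delta(F_\tau)$ modulo $q$, the reduction of $F_\tau$ has a double root and a simple root. Now apply Hensel's lemma and Lemma \ref{lem:orbits}.

(2) After applying an element of $G(\Z_q)$, we may assume that $F_\tau\equiv ax^3\pmod q$. The coefficient of $y^3$ has unit derivative. By moving $\tau$ within its residue class, we obtain a fibre $f=ax^3+bx^2y+cxy^2+dy^3$ with $q\mid b$, $q\mid c$, and $ad\equiv\kappa\pmod{q^2}$. Its Hessian is
\[(b^2-3ac)x^2+(bc-9ad)xy+(c^2-3bd)y^2\equiv-9ad\,x\Bigl(y+\frac{c}{3d}x\Bigr)\pmod{q^2}.\]
By Hensel's lemma the Hessian has linear factors $X\equiv x$ and $Y\equiv y+\frac c{3d}x$ modulo $q$, which we may normalize to have determinant $1$. A cubic form is diagonal in the factors of its Hessian, so $f=a'X^3+d'Y^3$. Evaluating $f$ shows that $a'\equiv a\pmod q$ and $d'\equiv d\pmod{q^2}$.

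Every unit of $\Z_q$ is a cube. Hence $\lambda^{3e}f$ is $G(\Z_q)$-equivalent to $x^3+\lambda^{6e}a'd'y^3$ for every unit $\lambda$. Since $q\nmid6e$, some $\lambda\equiv1\pmod q$ gives $\lambda^{6e}a'd'=\kappa$.
\end{proof}

\begin{lemma}\label{lem:prob}
For almost every $F\in\Zh^N$, all but finitely many primes are full, and for every $m\geq 1$ there are infinitely many nodal primes and infinitely many Eisenstein primes congruent to $-1$ modulo $m$.
\end{lemma}

\begin{proof}
The group $G(\F_p)\times(\F_p^\times)^{3e}$ acts on the forms over $\F_p$ with $\Delta\ne0$. Each orbit has at least $(p^3-p)(p-1)/36e$ elements, so there are $O_e(1)$ orbits. Since $3e\ge3$, the reductions of the $F_\tau$ for $\tau\in\F_p$ are uniform and $4$-wise independent. The number of them in a given orbit therefore has mean $\gg_e p$ and fourth central moment $O(p^2)$. Thus, with probability $1-O_e(p^{-2})$, they meet every orbit. In that case $p$ is full, by Hensel's lemma applied to \eqref{eq:etale}.

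The pairs $(F_\tau,F'_\tau)$ modulo $p$, for $\tau\in\F_p$, are uniform and pairwise independent. There are $p^3-p$ forms with a double root and a simple root, and the gradient of $\Delta$ is nonzero at each. There are $p^2-1$ nonzero forms with a triple root. So a given $\tau$ shows that $p$ is nodal with probability $(1+o(1))/p$. If $p\equiv2\pmod3$, it shows that $p$ is Eisenstein with probability $(1+o(1))/p^2$. By Bonferroni's inequality, $p$ is nodal with probability at least $\frac12+o(1)$, and in the second case Eisenstein with probability at least $(1+o(1))/p$.

Distinct primes are independent, and $\sum1/p$ diverges over $p\equiv-1\pmod{3m}$. The two Borel--Cantelli lemmas finish the proof.
\end{proof}

\section{Soluble curves in prescribed local orbits}\label{sec:descent}

We recall three classical results.

\subsection*{Reduced forms}
For each sign $\epsilon$, Davenport \cite{Dav} gives a semialgebraic set $\cF^\epsilon\subset\{f\in V(\R):0<\epsilon\Delta(f)\le1\}$ of finite volume, consisting of reduced forms. Every integral form with $0<\epsilon\Delta\le A^4$ is $G(\Z)$-equivalent to one in $A\cF^\epsilon$, and
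\begin{equation}\label{eq:dav}
\#\{f\in V(\Z)\cap A\cF^\epsilon:f\text{ irreducible}\}\sim\vol(\cF^\epsilon)A^4.
\end{equation}

\subsection*{Cubic fields}
Let $I\subset Q\subset P$ be finite sets of primes. Consider the cubic fields with $|\disc|\le Y$ that are unramified at $P$ and whose inert primes in $Q$ are exactly those in $I$. By the Davenport--Heilbronn theorem with local conditions \cite{DH,BST}, their number is asymptotic to
\begin{equation}\label{eq:DH}
\frac{Y}{3\zeta(3)}\Bigl(\frac13\Bigr)^{\#I}\Bigl(\frac23\Bigr)^{\#Q-\#I}\prod_{p\in P}\frac{p^2}{p^2+p+1}.
\end{equation}

\subsection*{Global duality}
Suppose that neither $D$ nor $-3D$ is a rational square. Put $M=M_D$, with Cartier dual $M^*\cong M_{-3D}$. Let $L_v\subset H^1(\Q_v,M)$ be subgroups, equal to the unramified subgroup for almost all $v$. They define a Selmer group $H^1_L(\Q,M)$, and their annihilators define $H^1_{L^\perp}(\Q,M^*)$. The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} states that
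\begin{equation}\label{eq:GW}
\dim H^1_L(\Q,M)-\dim H^1_{L^\perp}(\Q,M^*)=\sum_v\bigl(\dim L_v-\dim H^0(\Q_v,M)\bigr).
\end{equation}

For $k=Dt^2$ we take $\sqrt k=t\sqrt D$, so that $M_k=M$. Let $L_v(k)$ be the set of classes $\beta(f)$ with $\Delta(f)=k$ and $C_f(\Q_v)\neq\emptyset$. By Lemma \ref{lem:orbits}, this is the subgroup defining the $\phi$-Selmer group of $E_k$. By local duality its annihilator is $L_v(-27k)$, which defines the Selmer group of the dual isogeny. At the real place all these groups vanish.

\begin{lemma}\label{lem:local}
Let $p\ge5$.
\begin{enumerate}
\item If $v_p(k)=0$, then $L_p(k)$ is the unramified subgroup, and each of its elements comes from a form in $V(\Z_p)$.
\item If $v_p(k)=1$, then $H^1(\Q_p,M)=H^1(\Q_p,M^*)=0$.
\item If $p\equiv2\pmod3$ and $v_p(k)\in\{0,2\}$, then $\dim H^1(\Q_p,M)=1$, and $\dim L_p(k)$ is as follows.
\begin{center}
\renewcommand{\arraystretch}{1.2}
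\begin{tabular}{l|cc}
&$v_p(k)=0$&$v_p(k)=2$\\\hline
$k$ a square in $\Q_p$&$1$&$0$\\
$k$ a nonsquare in $\Q_p$&$0$&$1$
\end{tabular}
\end{center}
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the curve $E_k$ has good reduction, which gives the first claim. The zero class comes from $f_k^\circ$. Nonzero unramified classes exist only if $k$ is a square. In that case take $f\in V(\Z_p)$ irreducible modulo $p$. For a suitable unit $\lambda$, the two forms $\lambda^{-1}f(\lambda x,\pm y)$ have discriminant $\lambda^2\Delta(f)=k$, and they give both nonzero classes.

Part (2) and the first claim of (3) follow from the formula
\[\dim H^1(\Q_p,M)=\dim H^0(\Q_p,M)+\dim H^0(\Q_p,M^*).\]
The first column of the table follows from (1). If $k$ is a nonsquare of valuation $2$, then $k=-27\kappa^2$ with $v_p(\kappa)=1$. The form $x^3+\kappa y^3$ is irreducible of discriminant $k$, and its curve has the point $(1:0:1)$. So $L_p(k)\ne0$. If $k$ is a square of valuation $2$, apply this to $-27k$ and take annihilators.
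\end{proof}

Write $\mu_p$ for the Haar probability measure on $V(\Z_p)$. The point of the next proposition is that the constant does not depend on $z$.

\begin{proposition}\label{prop:many}
Fix a sign $\epsilon$. For each prime $p$, let $O_p\subset\{f\in V(\Q_p):\Delta(f)\neq0\}$ be stable under $G(\Q_p)$ and $(\Z_p^\times)^{3e}$. Suppose that
\begin{enumerate}
\item[(a)] every $O_p$ contains a form $f\in V(\Z_p)$ with $C_f(\Q_p)\ne\emptyset$;
\item[(b)] for all but finitely many $p$, the set $O_p$ contains every $f\in V(\Z_p)$ of unit discriminant;
\item[(c)] for every $m$, there are infinitely many $q\equiv-1\pmod m$ such that $O_q$ contains $f_k^\circ$ whenever $v_q(k)=2$;
\item[(d)] for every $m$, there are infinitely many $q\equiv-1\pmod m$ such that $O_q$ contains $x^3+\kappa y^3$ whenever $v_q(\kappa)=1$.
\end{enumerate}
Then there is a constant $c>0$ with the following property. For every large $z$ there are nonempty compact open sets $\cU_p\subset O_p\cap V(\Z_p)$, for $p\le z$, such that
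\[\liminf_{A\to\infty}A^{-4}\,\#\bigl\{f\in\cS\cap V(\Z)\cap A\cF^\epsilon:f\text{ irreducible},\ f\in\cU_p\text{ for all }p\le z\bigr\}\ge c\prod_{p\le z}\mu_p(\cU_p).\]
\end{proposition}

\begin{proof}
Let $S$ consist of the primes dividing $6e$, the exceptions to (b), and one further prime $p_0$. For $p\in S$, choose a form $f_p$ as in (a). We take $f_{p_0}$ irreducible modulo $p_0$. This is allowed because a smooth genus one curve over a finite field has a point.

Choose $m$, with prime divisors exactly $S$, such that $1+m\Z_p\subset(\Z_p^\times)^{12e}$ for all $p\in S$. Put $D_0=\epsilon\prod_{p\in S}p^{v_p(\Delta(f_p))}$. Choose $n_0$ prime to $m$ with $D_0n_0/\Delta(f_p)\in1+m\Z_p$ for all $p\in S$.

Let $R$ and $Q$ be disjoint finite sets of primes congruent to $-1$ modulo $m$, taken from (d) and (c) respectively. Their sizes are fixed in Step 1. Let $z$ exceed all the primes of $S\cup R\cup Q$, and put
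\[P=\{p\le z\}\setminus S,\qquad\delta_P=\prod_{p\in P}\frac p{p+1}.\]
Call an integer $n>1$ \emph{admissible} if it is squarefree, congruent to $n_0$ modulo $m$, and has no prime factor in $P$. The number of admissible $n\le Y$ is asymptotic to $c_0\delta_PY$, where $c_0>0$ depends only on $m$. For admissible $n$ put $D=D_0n$ and $M=M_D$. Neither $D$ nor $-3D$ is a square.

\medskip\noindent\emph{Step 1: discarding some $n$.}
A nonzero class $\xi$ in $H^1(\Q,M)$ or $H^1(\Q,M^*)$ is a torsor of three points with no rational point, so it defines a cubic field $K_\xi$. If $p\nmid3D$ and $\xi$ is unramified at $p$, then $K_\xi$ is unramified at $p$, and the localization $\xi_p$ is nonzero exactly when $p$ is inert. If $p\mid n$, then $\xi_p=0$ by Lemma \ref{lem:local}(2), so $v_p(\disc K_\xi)=1$. Let $i(\xi)$ be the number of primes of $Q$ that are inert in $K_\xi$.

Call an admissible $n$ \emph{good} if the following two conditions hold.
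\begin{enumerate}
\item[(G1)] Every nonzero $\xi\in H^1(\Q,M^*)$ unramified outside $S$ has $\xi_q\ne0$ for some $q\in R$.
\item[(G2)] Every nonzero $\xi$ in $H^1(\Q,M)$ or $H^1(\Q,M^*)$ unramified outside $S\cup R$ satisfies
\[\tfrac4{15}\#Q<i(\xi)<\tfrac6{15}\#Q.\]
\end{enumerate}

If $\xi$ violates (G1), then $K_\xi$ is unramified at $P$, has no inert prime in $R$, and satisfies $|\disc K_\xi|\le n\prod_{p\in S}p^5$. The field determines $n$. By \eqref{eq:DH}, at most $(C_S(2/3)^{\#R}+o(1))\delta_PY$ admissible $n\le Y$ fail (G1), where $C_S$ depends only on $S$.

If $\xi$ violates (G2), then $K_\xi$ is unramified at $P\setminus R$, satisfies $|\disc K_\xi|\le n\prod_{p\in S\cup R}p^5$, and again determines $n$. By \eqref{eq:DH} and Chebyshev's inequality, at most $(C_{S,R}/\#Q+o(1))\delta_PY$ admissible $n\leq Y$ fail (G2).

We now fix first $R$ and then $Q$, independently of $z$, so large that at least $(c_0/2+o(1))\delta_PY$ integers $n\le Y$ are good. Let $n$ be good.

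\medskip\noindent\emph{Step 2: a global class with prescribed localizations.}
For $p\in S$ we have $D=\lambda_p^{12e}\Delta(f_p)$ for some unit $\lambda_p$. The form $f_p'=\lambda_p^{3e}f_p$ lies in $O_p$ and has discriminant $D$, and its curve has a $\Q_p$-point.

Consider two systems of local conditions on $M$. Both are unramified outside $S\cup R$ and unrestricted at $R$. The first is zero at $S$, and the second is unrestricted at $S$. By (G1), both dual Selmer groups vanish. By \eqref{eq:GW}, the dimensions of the two Selmer groups differ by $\sum_{p\in S}\dim H^1(\Q_p,M)$. Hence the larger one surjects onto $\bigoplus_{p\in S}H^1(\Q_p,M)$.

So there is a class $\beta\in H^1(\Q,M)$, unramified outside $S\cup R$, with $\beta_p=\beta(f'_p)$ for all $p\in S$. It is nonzero because $\beta_{p_0}\ne0$.

\medskip\noindent\emph{Step 3: twisting.}
For $T\subset R\cup Q$ put $t=\prod_{q\in T}(-q)$ and $k=Dt^2$. Let $\Sel(T)\subset H^1(\Q,M)$ and $\Sel^*(T)\subset H^1(\Q,M^*)$ be the two isogeny Selmer groups of $E_k$.

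Let $p\in S$. Since $t\equiv1\pmod m$, we can write $t=\nu^{6e}$ with $\nu\in\Z_p^\times$. Multiplication by the cube $\nu^{3e}$ takes forms of discriminant $D$ to forms of discriminant $k$, and it preserves classes, curves, and the set $O_p$. So $L_p(k)=L_p(D)$, and $\beta_p$ comes from a form of discriminant $k$ in $O_p\cap V(\Z_p)$. Together with Lemma \ref{lem:local}, this shows that adding a prime $q$ to $T$ changes the local condition only at $q$, and changes it there according to the table.

Start with $T$ equal to the set of primes of $R$ at which $\beta$ is ramified. At these primes $D$ is a nonsquare, so the local condition is unrestricted. Thus $\beta\in\Sel(T)$. Both Selmer groups consist of classes unramified outside $S\cup R$. They will only shrink as we enlarge $T$, so (G2) continues to apply to them.

Suppose that $\Sel^*(T)$ contains a class $\xi\ne0$. By (G2), some $q\in Q$ has $\xi_q\ne0$. Then $-3D$ is a square in $\Q_q$ and $D$ is not. By the table, $q\notin T$, and adding $q$ to $T$ raises $\dim L_q$ from $0$ to $1$. This lowers $\dim\Sel^*(T)$ by one, so by \eqref{eq:GW} it leaves $\Sel(T)$ unchanged. Also $\beta_q=0$, since $\beta$ is unramified at $q$. We repeat this until $\Sel^*(T)=0$.

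Next suppose that $\Sel(T)$ contains a class $\xi\notin\F_3\beta$. We claim that some $q\in Q$ has $\beta_q=0$ and $\xi_q\ne0$. If not, then the three classes $\xi$ and $\xi\pm\beta$ vanish at every $q\in Q$ with $\beta_q=0$. At every other $q\in Q$ exactly two of them are nonzero, because $H^1(\Q_q,M)$ has order $3$. Hence
\[i(\xi)+i(\xi+\beta)+i(\xi-\beta)=2\,i(\beta),\]
which contradicts (G2).

For such a prime $q$, the number $D$ is a square in $\Q_q$, and $q\notin T$. Adding $q$ to $T$ lowers $\dim L_q$ from $1$ to $0$. This lowers $\dim\Sel(T)$ by one and keeps $\beta$. By \eqref{eq:GW} it leaves $\Sel^*(T)=0$. Repeating, we arrive at
\[\Sel(T)=\F_3\beta,\qquad\Sel^*(T)=0,\qquad\beta_q=0\ \text{ for all }q\in T\cap Q.\]

Since $M$ and $M^*$ have no rational points other than zero, we have $E_k(\Q)[3]=0$ and an exact sequence
\[0\to\Sel(T)\to\Sel_3(E_k)\to\Sel^*(T).\]
By Theorem \ref{thm:converse}, $E_k$ has rank one and $\Sha(E_k)[3]=0$. Let $f\in V(\Q)$ have discriminant $k$ and class $\beta$. Then $f$ is irreducible and $C_f\cong E_k$, so $f\in\cS$.

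\medskip\noindent\emph{Step 4: counting.}
At each prime $p$, the form $f$ is $G(\Q_p)$-equivalent to an integral form. For $p\in S$ we found such a form in $O_p$ in Step 3. For $p\in T\cap R$, the two nonzero classes come from the forms $x^3\pm\kappa y^3\in O_p$ with $-27\kappa^2=k$. For $p\in T\cap Q$ we can take $f_k^\circ\in O_p$. At the remaining primes we use Lemma \ref{lem:local}(1) and (2).

Since $G(\A_{\mathrm f})=G(\Zh)G(\Q)$, we may take $f\in V(\Z)$. We have $0<\epsilon\Delta(f)\le C_1n$, where $C_1=|D_0|\prod_{q\in R\cup Q}q^2$. So we may take $f\in A\cF^\epsilon$ whenever $n\le A^4/C_1$. Distinct $n$ give distinct discriminants.

For $p\in S\cup R\cup Q$, let $\cU_p$ be the set of forms in $O_p\cap V(\Z_p)$ with $v_p(\Delta)\le v_p(D_0)+2$. It is compact and open, because the orbits of $G(\Q_p)\times(\Z_p^\times)^{3e}$ on $\{\Delta\ne0\}$ are open. For the other $p\le z$, let $\cU_p$ be the set of integral forms of unit discriminant, which has measure $(1-p^{-1})(1-p^{-2})\le p/(p+1)$.

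Our forms lie in every $\cU_p$, and there are at least $(c_0/(2C_1)+o(1))\delta_PA^4$ of them. Since $\prod_{p\le z}\mu_p(\cU_p)\le2^{\#R+\#Q}\delta_P$, the proposition follows.
\end{proof}

\section{Solubility probabilities that are 1}\label{sec:one}

We now prove Theorem \ref{thm:fibre}. We first make precise the idea of a probability conditional on all local data.

\subsection*{Limit functions}
Give $\A^n=\R^n\times\A_{\mathrm f}^n$ the Haar measure for which $[0,1]^n\times\Zh^n$ has volume one. It is invariant under $\GL_n(\Q)$. For $L>0$ and $x\in\A^n$, write $L*x=(Lx_\infty,x_{\mathrm f})$.

\begin{definition}
A set $\cT\subset\Q^n$ has \textbf{limit} $\theta\in L^\infty(\A^n)$ along a sequence $A_j\to\infty$ if
\[A_j^{-n}\sum_{x\in\cT}\varphi(A_j^{-1}*x)\longrightarrow\int_{\A^n}\varphi\,\theta\]
for every continuous function $\varphi$ of compact support.
\end{definition}

The set $\Q^n$ has limit $1$, and a proper Zariski closed subset has limit $0$. By weak compactness, every $\cT$ therefore has a limit, with values in $[0,1]$, along a subsequence of any given sequence. The convergence then also holds when $\varphi$ is the indicator function of a relatively compact set whose boundary has measure zero. We use three further properties.
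\begin{enumerate}
\item[(L1)] Linear inequalities between indicator functions pass to the limits, almost everywhere.
\item[(L2)] The limit of $\cT\times\cT'$ is $\theta(x)\theta'(x')$. If $\pi\colon\Q^m\to\Q^n$ is linear and surjective, then the limit of $\pi^{-1}(\cT)$ is $\theta\circ\pi$.
\item[(L3)] If $\theta$ is a limit of $\cT$, then so is $\theta(L*x)$. A weak-$*$ limit of a sequence of limits of $\cT$ is again a limit of $\cT$.
\end{enumerate}
The first is clear. For (L2), test against product functions, and use $\GL_m(\Q)$ to make $\pi$ a coordinate projection. For (L3), replace $A_j$ by $LA_j$, and use a diagonal argument.

\subsection*{Setting up}
Let $\Omega$ be the product of the unit ball in $\R^N$ with $\Zh^N$. Let $\Omega^{\mathrm{loc}}$ be the set of $F=(F_v)\in\Omega$ with $X_{F_p}(\Q_p)\ne\emptyset$ for every $p$. It has relative measure $\prod_p\rho(p)$.

Choose a sequence $A_j$ along which the upper density of $\cB\cap\Z^N$ is attained, and along which $\cB$ has a limit $h$ and $\cS$ has a limit $g$. That upper density is the mean of $h$ on $\Omega$. So it suffices to prove that
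\[Z=\{F\in\Omega^{\mathrm{loc}}:h(F)>0\}\]
has measure zero. We assume that it has positive measure, and reach a contradiction after three phases.

\subsection{Phase I: rational fibres}

\begin{lemma}\label{lem:I}
For almost every $F\in Z$ we have $\sum_{s\in B(\Q)}g(F_s)<\infty$.
\end{lemma}

\begin{proof}
Let $\mathbf 1_s$ be the indicator function of $\{F\in U_s(\Q):F_s\in\cS\}$. For distinct $s,s'\in B(\Q)$, the linear map $F\mapsto(F_s,F_{s'})$ is surjective. By (L2), $\mathbf 1_s$ has limit $g(F_s)$, and $\mathbf 1_s\mathbf 1_{s'}$ has limit $g(F_s)g(F_{s'})$.

Let $J\subset B(\Q)$ be finite, and put $\Gamma(F)=\sum_{s\in J}g(F_s)$. For every $u\in\Q$ we have
\[u^2\mathbf 1_\cB\le\Bigl(\sum_{s\in J}\mathbf 1_s-u\Bigr)^2.\]
By (L1), the inequality $u^2h\le\Gamma+(\Gamma-u)^2$ holds for all $u\in\Q$ at almost every $F$. Letting $u$ tend to $\Gamma(F)$ gives $h\Gamma\le1$. Now let $J$ increase to $B(\Q)$.
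\end{proof}

\subsection{Phase II: adelic fibres}
Choose $L_j\to\infty$ such that the functions $g_j(f)=g(L_j*f)$ have a weak-$*$ limit $g^*$. By (L3), $g^*$ is a limit of $\cS$. By (L2), it is invariant under the countable group generated by $G(\Q)$ and the rational cubes. We fix a Borel representative with values in $[0,1]$ that is invariant at every point. Put $\Sigma=\prod_v\Sigma_v$.

\begin{lemma}\label{lem:II}
For every $\sigma\in\Sigma$, we have $g^*(F_\sigma)=0$ for almost every $F\in Z$.
\end{lemma}

\begin{proof}
Define $H_j>0$ by $H_j^{3(e_1+\dots+e_r)}=L_j$. Primitive integer vectors have positive density in every primitive residue class and every real open set. So we can choose tuples $s^{(j)}$ of primitive vectors such that $\sigma^{(j)}=H_j^{-1}*s^{(j)}$ converges to $\sigma$ in $\Sigma$. Here the real components of all the blocks are rescaled. We have $g(F_{s^{(j)}})=g_j(F_{\sigma^{(j)}})$.

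The heights of the $s^{(j)}$ tend to infinity. By Lemma \ref{lem:I} and dominated convergence,
\[\int_Zg_j(F_{\sigma^{(j)}})\,dF\longrightarrow0.\]
The vectors of monomials of $\sigma^{(j)}$ converge to that of $\sigma$, which is nonzero at infinity and primitive at every prime. So there are $T_j\in\GL_N(\R)\times\GL_N(\Zh)$, tending to the identity, with $F_{\sigma^{(j)}}=(T_jF)_\sigma$ for all $F$. Since $\mathbf 1_Z\circ T_j^{-1}\to\mathbf 1_Z$ in $L^1$, we obtain $\int_Zg_j(F_\sigma)\,dF\to0$.

The image of the measure $\mathbf 1_Z\,dF$ under $F\mapsto F_\sigma$ has an integrable density on $V(\A)$. Therefore $\int_Zg^*(F_\sigma)\,dF=0$.
\end{proof}

\subsection{Phase III: averaging over orbits}
Give $G(\Q)\backslash G(\A)$ its invariant probability measure, and define
\[\bar g(f)=\int_{G(\Q)\backslash G(\A)}g^*(\gamma f)\,d\gamma.\]
This function is $G(\A)$-invariant. Since $G(\A)$ preserves Haar measure on $V(\A)$, Fubini's theorem gives
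\begin{equation}\label{eq:gbar}
g^*=0\quad\text{almost everywhere on }\{\bar g=0\}.
\end{equation}

By Lemma \ref{lem:prob}, there is a prime $\ell\nmid6e$ such that
\[Z_\ell=\{F\in Z:\ell\text{ is nodal for }F\}\]
has positive measure. Put $\Sigma^\ell=\prod_{v\ne\ell}\Sigma_v$. We write elements of $V(\A)$ as pairs, with the $\ell$-component second. Let $Z^\flat$ be the set of $F\in\Omega$ such that
\[\bar g(F_\sigma,f_u^\circ)=0\qquad\text{for almost every }(\sigma,u)\in\Sigma^\ell\times\Z_\ell^\times.\]

\begin{lemma}\label{lem:III}
Almost every $F\in Z_\ell$ lies in $Z^\flat$.
\end{lemma}

\begin{proof}
Let $Z'$ be the set of $F\in\A^N$ with $g^*(F_\sigma,F_\tau)=0$ for almost every $(\sigma,\tau)\in\Sigma^\ell\times\Z_\ell$. By Lemma \ref{lem:II} and Fubini's theorem, $Z'$ contains almost all of $Z$.

Consider the set of $F$ for which $\{\gamma\in G(\A):\gamma F\in Z'\}$ has measure zero. It is $G(\A)$-invariant, so by Fubini's theorem it meets $Z'$ in a null set. We may therefore fix $F\in Z_\ell$ and assume that there is a set $\Theta\subset G(\A)$ of positive measure with $\Theta F\subset Z'$. After shrinking $\Theta$, it injects into $G(\Q)\backslash G(\A)$. For almost every $(\sigma,\tau)$ we have
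\begin{equation}\label{eq:zero}
\int_\Theta g^*\bigl(\gamma(F_\sigma,F_\tau)\bigr)\,d\gamma=0.
\end{equation}

For $j\ge1$ and $u\in\Z_\ell^\times$, let $\tau_j(u)$ be the solution of $\Delta(F_\tau)=\ell^{12ej}u$ given by Lemma \ref{lem:reach}(1). The map $(\sigma,u)\mapsto(\ell^j\sigma,\tau_j(u))$ multiplies measures by a positive constant. So for almost every $(\sigma,u)$, equation \eqref{eq:zero} holds at $(\ell^j\sigma,\tau_j(u))$ for all $j$. Fix such a pair, and put $f=(F_\sigma,f_u^\circ)$.

The $\ell$-adic form $\ell^{-3ej}F_{\tau_j(u)}$ has discriminant $u$ and a root over $\Q_\ell$. By Lemma \ref{lem:orbits}, it equals $\gamma_jf_u^\circ$ for some $\gamma_j\in G(\Q_\ell)$. Since $F_{\tau_j(u)}$ is primitive, the elements $\gamma_j$ leave every compact set. We have
\[(F_{\ell^j\sigma},F_{\tau_j(u)})=\ell^{3ej}\gamma_jf,\]
and $g^*$ is invariant under the rational cube $\ell^{3ej}$. Hence $\int_\Theta g^*(\gamma\gamma_jf)\,d\gamma=0$ for all $j$.

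By strong approximation, the only $G(\Q_\ell)$-invariant vectors in $L^2(G(\Q)\backslash G(\A))$ are the constants. The Howe--Moore theorem \cite{HM} says that in a unitary representation of $G(\Q_\ell)$ with no nonzero invariant vector, all matrix coefficients vanish at infinity. So our integrals converge to $\vol(\Theta)\,\bar g(f)$. Therefore $\bar g(f)=0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:fibre}]
For $F\in\Omega$, let $\eta_z(F)$ be the probability that we obtain a form outside $Z^\flat$ when the components $F_p$ with $p>z$ are replaced by independent Haar random ones. By L\'evy's zero--one law, $\eta_z(F)\to0$ as $z\to\infty$ for almost every $F\in Z^\flat$. By Lemma \ref{lem:III}, we can fix one $F\in Z_\ell$ such that
\begin{itemize}
\item $\eta_z(F)\to0$;
\item the conclusion of Lemma \ref{lem:prob} holds;
\item for each place $v$, the variety $X_{F_v}$ and its generic fibre over $B$ are smooth.
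\end{itemize}

Put $O_v=O_v(F_v)$ for $v\ne\ell$, and put $O_\ell=\{\gamma f_u^\circ:\gamma\in G(\Q_\ell),\ u\in\Z_\ell^\times\}$. The $\Q_p$-points of the smooth variety $X_{F_p}$ exist and so are Zariski dense. Hence some smooth fibre has a $\Q_p$-point. This gives hypothesis (a) of Proposition \ref{prop:many}, which is obvious at $\ell$. Hypotheses (b), (c), and (d) follow from Lemmas \ref{lem:reach} and \ref{lem:prob}. By Lemma \ref{lem:orbits} and scaling, there is a sign $\epsilon$ such that $O_\infty$ contains all real forms with $\epsilon\Delta>0$.

Let $c$ be the constant of Proposition \ref{prop:many}. For large $z\geq\ell$, let $\cU_p$ be the corresponding sets, and put
\[\mathcal W=\cF^\epsilon\times\prod_{p\le z}\cU_p\times\prod_{p>z}V(\Z_p).\]
By \eqref{eq:dav}, the number of irreducible forms in $A\cF^\epsilon$ of norm greater than $bA$ is at most $(\varepsilon(b)+o(1))A^4$, where $\varepsilon(b)\to0$ as $b\to\infty$. So no mass escapes to infinity in the count of Proposition \ref{prop:many}. Since $g^*$ is a limit of $\cS$, we obtain
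\begin{equation}\label{eq:lower}
\int_{\mathcal W}g^*\ge c\prod_{p\le z}\mu_p(\cU_p).
\end{equation}

We now bound this integral from above. Let $v\le z$ range over the real place and the primes up to $z$. For $f\in\prod_{v\le z}V(\Q_v)$, let $\omega(f)$ be the measure of the set of $f'\in\prod_{p>z}V(\Z_p)$ such that $\bar g$ is positive at the adelic form with components $f$ and $f'$. The function $\omega$ is invariant under $\prod_{v\le z}G(\Q_v)$.

A random fibre of a Haar random element of $\prod_{p>z}\Z_p^N$ is a Haar random element of $\prod_{p>z}V(\Z_p)$. By the definitions of $Z^\flat$ and $\eta_z$, and by Fubini's theorem, it follows that
\[\omega\bigl((F_{\sigma_v})_{v\le z,\,v\ne\ell},\ f_u^\circ\bigr)\le\eta_z(F)\]
for almost all $(\sigma_v)$ and $u$. The maps $(\gamma,\sigma_v)\mapsto\gamma F_{\sigma_v}$ and $(\gamma,u)\mapsto\gamma f_u^\circ$, restricted to $\Delta\neq0$, are submersions onto $O_v$ and $O_\ell$. Hence $\omega\le\eta_z(F)$ almost everywhere on $\prod_{v\le z}O_v$. With \eqref{eq:gbar}, this gives
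\[\int_{\mathcal W}g^*\le\eta_z(F)\,\vol(\cF^\epsilon)\prod_{p\le z}\mu_p(\cU_p).\]

Comparing with \eqref{eq:lower}, we find that $c\le\eta_z(F)\vol(\cF^\epsilon)$ for all large $z$. This is impossible, since $\eta_z(F)\to0$. So $Z$ has measure zero.
\end{proof}

\section{Density of rational points}\label{sec:dense}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Here $B=(\P^1)^r$ with $r=n-1$, and every $e_i$ equals $1$. Write $z_0=(x:y),z_1,\dots,z_r$ for the coordinates on $(\P^1)^n$, and fix $s\in B(\Q)$. For $0\le j\le r$, let $X_j\subset X_F$ be the locus where $z_i=s_i$ for all $i>j$. It is a cyclic triple cover of $(\P^1)^{j+1}$, with $X_0=C_{F_s}$ and $X_r=X_F$.

For $j\ge1$, forgetting $z_j$ defines a fibration in plane cubics $\pi_j\colon X_j\to(\P^1)^j$. Its restriction to $X_{j-1}$ is the triple covering map. Consider the following conditions on $F$:
\begin{itemize}
\item every $X_j$ is smooth, and hence geometrically irreducible;
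\item for every $j\ge1$, some fibre of $\pi_j$ over the branch divisor of $X_{j-1}$ is smooth.
\end{itemize}
Both hold for general $F$. The first follows from Bertini's theorem. For the second, the pairs consisting of a form and a point of that branch divisor make up an irreducible variety, and on it the fibre is not always singular. Let $U_s$ be a dense open set on which both conditions hold.

By Theorems \ref{thm:fibre} and \ref{thm:main}, for $100\%$ of the everywhere locally soluble $X_F$ there is an $s$ with $F\in U_s$ and $F_s\in\cS$. For such $F$ and $s$, we show by induction that $X_j(\Q)$ is dense in $X_j(\R)$. Zariski density follows, since $X_j$ is smooth and irreducible.

Real cube roots are unique, so $X_j(\R)\to\P^1(\R)^{j+1}$ is a homeomorphism. In particular, the real locus of a smooth curve $C_f$ is a circle, and $C_f(\Q)$ is dense in it as soon as it is infinite. This proves the case $j=0$.

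Let $j\ge1$, and let $W\subset(\P^1)^j$ be the open set over which $\pi_j$ is smooth. Let $\cT\subset\pi_j^{-1}(W)$ be the locus of points $P$ with $12!\,(3P-H)\sim0$ on their fibre, where $H$ is the class of a line section. The map $\cT\to W$ is finite and \'etale. The irreducible variety $X_{j-1}\cap\pi_j^{-1}(W)$ is ramified over $W$, so it is not a component of $\cT$. As it has the same dimension as $\cT$, it is not contained in $\cT$.

By induction, the rational points of $X_{j-1}$ lying over $W$ and outside $\cT$ are therefore dense in $X_{j-1}(\R)$. Their images are dense in $\P^1(\R)^j$. For each such point $P$, the class $3P-H$ has infinite order, by Mazur's theorem \cite{Mazur}. So the rational points on the fibre through $P$ are dense in its real locus. The real loci of these fibres have dense union in $X_j(\R)$, which completes the induction.
\end{proof}

\section{Numerical bounds}\label{sec:num}

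\begin{proposition}\label{prop:num}
For every choice of $r$, $n_i$, and $e_i$, we have $\prod_p\rho(p)>1-6\cdot10^{-5}$.
\end{proposition}

\begin{proof}
Let $\alpha_p$ be the probability that a Haar random $f\in V(\Z_p)$ has $C_f(\Q_p)=\emptyset$. Fibres over at most four points of a line in $B$ with distinct reductions are independent and Haar random. Hence $1-\rho(2)\le\alpha_2^3$, and $1-\rho(p)\le\alpha_p^4$ for $p\ge3$.

If the reduction of $f$ has a simple root in $\P^1(\F_p)$, then $f$ has a root over $\Q_p$, and $C_f$ has a point. The other reductions are the $(p-1)(p^3-p)/3$ irreducible forms, the $p^2-1$ nonzero forms with a triple root, and zero.

For $p\ge5$, an irreducible reduction gives a smooth genus one curve over $\F_p$, whose points lift. So $\alpha_p\le p^{-2}$.

For $p=3$, condition on the reduction of $f$. The values of $f$ at lifts of the four points of $\P^1(\F_3)$ are independent, and each unit value is a cube with probability $\frac13$. An irreducible reduction gives four unit values, and a triple root gives three. Hence
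\[\alpha_3\le\frac1{81}\Bigl(16\Bigl(\frac23\Bigr)^4+8\Bigl(\frac23\Bigr)^3+1\Bigr)=\frac{529}{6561}.\]

For $p=2$ every unit is a cube, and a nonzero reduction either takes a nonzero value or has three simple roots. So $C_f(\Q_2)=\emptyset$ forces $f=2f'$, where the reduction of $f'$ has no simple rational root. Hence $\alpha_2\le\frac1{16}\cdot\frac6{16}=\frac3{128}$.

Altogether,
\[1-\prod_p\rho(p)\le\Bigl(\frac3{128}\Bigr)^3+\Bigl(\frac{529}{6561}\Bigr)^4+\sum_{p\ge5}p^{-8}<(1.29+4.23+0.31)\cdot10^{-5}.\qedhere\]
\end{proof}

\begin{remark}
For the varieties of Theorem \ref{thm:dense}, the product is less than $1$. Take a binary cubic $f$ that is irreducible modulo $p$. If $F\equiv p\,f(z_0)\cdots f(z_r)\pmod{p^2}$, then $F$ has valuation $1$ at every primitive argument, so $X_F(\Q_p)=\emptyset$.
\end{remark}

\begin{thebibliography}{NSW08}

\bibitem[BK23]{BK2} L. Beneish and C. Keyes, \emph{On the proportion of locally soluble superelliptic curves}, Finite Fields Appl. \textbf{85} (2023).

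\bibitem[BK24]{BK} L. Beneish and C. Keyes, \emph{How often does a cubic hypersurface have a rational point?}, arXiv:2405.06584.

\bibitem[Bha14]{Bh} M. Bhargava, \emph{A positive proportion of plane cubics fail the Hasse principle}, arXiv:1402.1131.

\bibitem[BES20]{BES} M. Bhargava, N. Elkies, and A. Shnidman, \emph{The average size of the $3$-isogeny Selmer groups of elliptic curves $y^2=x^3+k$}, J. Lond. Math. Soc. (2) \textbf{101} (2020), 299--327.

\bibitem[BST13]{BST} M. Bhargava, A. Shankar, and J. Tsimerman, \emph{On the Davenport--Heilbronn theorems and second order terms}, Invent. Math. \textbf{193} (2013), 439--499.

\bibitem[BT99]{BT} F. Bogomolov and Y. Tschinkel, \emph{On the density of rational points on elliptic fibrations}, J. Reine Angew. Math. \textbf{511} (1999), 87--93.

\bibitem[BLS23]{BLS} T. Browning, P. Le Boudec, and W. Sawin, \emph{The Hasse principle for random Fano hypersurfaces}, Ann. of Math. (2) \textbf{197} (2023), 1115--1203.

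\bibitem[BZ26]{BZ} T. Browning and A. Zanoli, \emph{$99.99\%$ of cubic surfaces have a rational point}, arXiv:2611.33932.

\bibitem[CTS26]{CTS} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{Hasse principles from BSD for small Selmer corank}, arXiv:2612.02859.

\bibitem[Dav51]{Dav} H. Davenport, \emph{On the class-number of binary cubic forms I, II}, J. London Math. Soc. \textbf{26} (1951), 183--198.

\bibitem[DH71]{DH} H. Davenport and H. Heilbronn, \emph{On the density of discriminants of cubic fields II}, Proc. Roy. Soc. London Ser. A \textbf{322} (1971), 405--420.

\bibitem[FW23]{FW} Y. Fan and X. Wan, \emph{$p$-adic Waldspurger formula for non-split primes and converse of Gross--Zagier and Kolyvagin theorem}, preprint, 2023.

\bibitem[FS26]{FS} C. Frei and E. Sofos, \emph{Random conic bundle surfaces satisfy the Hasse principle}, arXiv:2604.07047.

\bibitem[HB07]{HB} D. R. Heath-Brown, \emph{Quadratic class numbers divisible by $3$}, Funct. Approx. Comment. Math. \textbf{37} (2007), 203--211.

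\bibitem[HM79]{HM} R. Howe and C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. \textbf{32} (1979), 72--96.

\bibitem[Kon02]{Kondo} S. Kond\=o, \emph{The moduli space of curves of genus $4$ and Deligne--Mostow's complex reflection groups}, Adv. Stud. Pure Math. \textbf{36} (2002), 383--400.

\bibitem[Kri20]{Kriz} D. Kriz, \emph{Supersingular main conjectures, Sylvester's conjecture and Goldfeld's conjecture}, preprint, 2020.

\bibitem[Maz77]{Mazur} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES \textbf{47} (1977), 33--186.

\bibitem[MR10]{MR} B. Mazur and K. Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. \textbf{181} (2010), 541--575.

\bibitem[NSW08]{NSW} J. Neukirch, A. Schmidt, and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[Not26]{Notes} \emph{Notes on the $p$-converse to the Gross--Zagier and Kolyvagin theorem for odd $p$, as announced by OpenAI}, arXiv:2612.09147.

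\bibitem[OA26]{OA} OpenAI, preprint on the $p$-converse theorem for elliptic curves over $\Q$ of Selmer corank at most one, 2026, \texttt{github.com/openai/math}. This is reference [OA2] of \cite{CTS}.

\bibitem[PV04]{PV} B. Poonen and J. F. Voloch, \emph{Random Diophantine equations}, in Arithmetic of higher-dimensional algebraic varieties, Progr. Math. \textbf{226}, Birkh\"auser, 2004, 175--184.

\bibitem[SS23]{SS} A. N. Skorobogatov and E. Sofos, \emph{Schinzel Hypothesis on average and rational points}, Invent. Math. \textbf{231} (2023), 673--739.

\bibitem[SD01]{SD} P. Swinnerton-Dyer, \emph{The solubility of diagonal cubic surfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{34} (2001), 891--912.

\end{thebibliography}

\end{document}
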